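# The logarithmic Lipman–Zariski problem and Faber's conjectures on normal crossings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a normal complex space and $D$ a reduced divisor with smooth complement. We prove that $(X,D)$ is toroidal if and only if its logarithmic tangent sheaf is locally free and its logarithmic residues are bounded. Consequently, an algebraic pair with locally free logarithmic tangent sheaf is toroidal as soon as it is log canonical in codimension two. We also prove, in every characteristic, that a singular hypersurface has normal crossings if and only if its singular scheme is reduced of pure codimension two in the ambient space. This settles two conjectures of Faber.

## 1. Introduction

A *pair* $(X,D)$ is a normal complex space with a reduced Weil divisor. It is *free* if the sheaf $\mathcal T_X(-\log D)$ of vector fields tangent to $D$ is locally free. It is *toroidal* at $x$ if its germ at $x$ is isomorphic to a germ of a normal toric variety with its full boundary.

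A section of the dual sheaf $\Omega_X^{[1]}(\log D)$ has a residue, which is a meromorphic function on $D$. The pair has *bounded residues* at $x$ if the residue of every germ at $x$ is bounded near $x$. Equivalently, these residues are holomorphic on the normalization of $(D,x)$.

Toroidal pairs are free. The logarithmic Lipman–Zariski problem, posed by Bergner [Be], asks when the converse holds.

### Previous results

Bergner [Be, Theorem 1.4] proved that a free algebraic pair is toroidal if it is log canonical, or if its logarithmic 1-forms are locally generated by closed forms.

For $D=0$ the problem is the classical Lipman–Zariski conjecture. A variety with locally free tangent sheaf is smooth if its singular locus has codimension at least three [Fl], or if it is log canonical [Dr, GK]. A September 2026 preprint of OpenAI proposes a counterexample in dimension two; see [Co, §1]. We do not use that construction.

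For smooth $X$, free pairs are K. Saito's free divisors. Here bounded residues are equivalent to $D$ having normal crossings in codimension one [GS]. Faber asked whether such a free divisor has normal crossings everywhere [Fa, Question 5]. She also made two conjectures [Fa, Conjectures 1 and 2]:

1. A free divisor with radical Jacobian ideal has smooth normalization, and hence normal crossings.
2. A divisor whose Jacobian ideal is radical and equidimensional of height two is free.

Her question was answered for divisors with smooth normalization [GS, Fa] and for quasihomogeneous divisors [LS]. To our knowledge it has remained open even for surfaces in $\mathbb C^3$.

### New results

**Theorem A.** *A pair $(X,D)$ is toroidal at $x$ if and only if:*

*(i) $\mathcal T_X(-\log D)$ is free at $x$;*

*(ii) the residues are bounded at $x$;*

*(iii) $X\setminus D$ is smooth near $x$.*

Only normality is assumed about the singularities of $X$ along $D$. For surfaces, (iii) is automatic at points of $D$.

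Condition (ii) is needed. On $X=\{x^d+y^d+z^d=0\}$ with $D=\{z=0\}$, the radial field and $y^{d-1}\partial_x-x^{d-1}\partial_y$ form a logarithmic basis. The dual basis has residues $1$ and $-x/y^{d-1}$, and the latter is unbounded for $d\ge3$.

**Corollary B.** *Let $(X,D)$ be a free algebraic pair. Its non-toroidal locus is empty or of pure codimension two, and equals its non-log-canonical locus. In particular, if $(X,D)$ is log canonical outside a subset of codimension at least three, then it is toroidal everywhere.*

This is a common generalization of Flenner's theorem and Bergner's log canonical theorem. The example above shows that "three" cannot be replaced by "two".

For smooth $X$, Theorem A answers Faber's question. An independent argument gives more, with no freeness hypothesis and in any characteristic.

**Theorem C.** *Let $\Bbbk$ be an algebraically closed field, $P=\Bbbk[[x_1,\dots,x_n]]$, and $h\in P$ a nonzero reduced nonunit. Put $\mathcal O=P/(h)$. Let $J\subset\mathcal O$ be generated by the partial derivatives of $h$, and let $\Sigma=\operatorname{Spec}\mathcal O/J$ be the singular scheme. The following are equivalent.*

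*(a) $h=x_1\cdots x_r$ in suitable coordinates.*

*(b) $\operatorname{Der}(-\log h)=\{\xi:\xi h\in(h)\}$ is free, and $\Sigma$ is reduced at its points of codimension two in $\operatorname{Spec}P$.*

*(c) $\Sigma$ is empty, or reduced of pure codimension two in $\operatorname{Spec}P$.*

*(d) $J$ is the conductor of the normalization of $\mathcal O$.*

*Moreover, if $\Sigma$ is reduced, with components of any dimensions, then every irreducible component of $\operatorname{Spec}\mathcal O$ is normal.*

For convergent $h$ over $\mathbb C$, these conditions are unchanged by completion, and a radical ideal of partial derivatives contains $h$. Thus (c)⇒(a) proves both of Faber's conjectures.

Finally, we describe what happens without (iii). Formally, the pair is then a bundle of toric pairs, in codimension one, over a base with free tangent sheaf.

**Theorem D.** *Suppose that (i) and (ii) hold at $x$. Then there are a normal affine monoid $\Gamma$ without nonzero units and a grading $\widehat{\mathcal O}_{X,x}=\prod_{w\in\Gamma}R_w$ with the following properties.*

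1. *$S=R_0$ is a normal complete local domain, and $\operatorname{Der}_{\mathbb C}(S)$ is free.*
2. *Each $R_w$ is a reflexive $S$-module of rank one. The maps $R_w\otimes_SR_{w'}\to R_{w+w'}$ are isomorphisms in codimension one.*
3. *The ideals of the branches of $D$ are the ideals $\prod_{w\notin F}R_w$, where $F$ runs over the facets of $\Gamma$.*

### Methods

Bergner obtained torus actions from closed forms. We obtain them from bounded residues. Freezing the residues at $x$ produces a vector field whose semisimple part generates a $\mathbb C^*$-action fixing a branch of $D$. The use of formal Jordan decompositions in this subject goes back to Saito [Sa].

For Theorem C we present the normalization by a square matrix, as in [MP], and use the naturality of its Atiyah class. This replaces the formula of Piene used in [GS, Fa], which requires a smooth normalization. We then apply a connectedness theorem to the diagonal, following the idea of Fulton and Hansen [FH].

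Sections 2 and 3 prove A, B and D. Section 4 proves C and can be read independently.

## 2. Bounded residues produce a grading

Assume (i) and (ii). We use two theorems of Seidenberg [Se1, Se2] on Noetherian $\mathbb Q$-algebras. A derivation of a domain preserves its normalization. A derivation preserving an ideal preserves its minimal primes.

### 2.1. Set-up

If some logarithmic vector field does not preserve the maximal ideal at $x$, its flow gives a decomposition
$$(X,D,x)\cong(\mathbb C,0)\times(X',D',x').$$
Each of (i)–(iii) passes to $(X',D',x')$, and the conclusions of Theorems A and D pass back to the product. We may therefore assume that **every logarithmic vector field preserves the maximal ideal**, and that $n=\dim X>0$.

Let $(R,\mathfrak m)$ be the completion of $\mathcal O_{X,x}$. It is a normal domain. The branches $D_1,\dots,D_k$ give height one primes $\mathfrak p_1,\dots,\mathfrak p_k$ with valuations $v_1,\dots,v_k$. Put
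$$I=\bigcap_i\mathfrak p_i,\qquad \mathfrak p_i^{(a)}=\{f\in R:v_i(f)\ge a\}.$$

Let $L$ be the module of $\mathbb C$-derivations of $R$ preserving every $\mathfrak p_i$. Such derivations are continuous and preserve every $\mathfrak p_i^{(a)}$. They are described by linear equations on their values on generators of $\mathfrak m$, so flatness gives $L=\mathcal T_X(-\log D)_x\otimes R$. Thus $L$ is free of rank $n$ and preserves $\mathfrak m$. Call an ideal *stable* if $L$ preserves it.

Choose a basis $\xi_1,\dots,\xi_n$ of $L$ and generators $z_l$ of $\mathfrak m$. Let $\mathfrak d$ be the ideal of $n\times n$ minors of $(\xi_jz_l)$. It is independent of these choices.

**Lemma 2.1.** *The radical of every nonzero stable ideal contains $\mathfrak d$. Every height one prime containing $\mathfrak d$ is one of the $\mathfrak p_i$. If (iii) holds, then $I\subset\sqrt{\mathfrak d}$.*

*Proof.* A complete local domain of dimension $s$ with coefficient field $\mathbb C$ is finite over $\mathbb C[[y_1,\dots,y_s]]$. It therefore has at most $s$ linearly independent derivations. Apply this to $R/\mathfrak q$, where $\mathfrak q$ is a minimal prime of a nonzero stable ideal. We obtain $\mathfrak d\subset\mathfrak q$.

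For the other assertions, choose the $\xi_j$ and $z_l$ convergent. The $\xi_j$ span the tangent space outside $D\cup\operatorname{Sing}X$, so the minors have no common zero there. Now use the analytic Nullstellensatz and the normality of $X$. ∎

### 2.2. Euler fields

Call $\theta\in L$ an *Euler field* for $\mathfrak p=\mathfrak p_i$ if
$$(\theta-a)\,\mathfrak p^{(a)}\subset\mathfrak p^{(a+1)}\qquad\text{for all }a\ge0.$$

For $\delta\in L$, the semisimple parts of $\delta$ on the finite-dimensional algebras $R/\mathfrak m^l$ are compatible derivations. They define a derivation $\delta_s$ of $R$. Modulo each $\mathfrak m^l$, it is a polynomial in $\delta$. Since ideals are closed, $\delta_s$ preserves every ideal preserved by $\delta$, so $\delta_s\in L$. It also commutes with every element of $L$ that commutes with $\delta$. We call $\delta$ *semisimple* if $\delta=\delta_s$.

Semisimple parts are compatible with invariant subquotients. This gives the following criterion.

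> $(*)$ If $\delta-a$ is nilpotent on $(\mathfrak p^{(a)}+\mathfrak m^l)/(\mathfrak p^{(a+1)}+\mathfrak m^l)$ for all $a$ and $l$, then $\delta_s$ is an Euler field for $\mathfrak p$.

**Proposition 2.2.** *Each $\mathfrak p=\mathfrak p_i$ has an Euler field.*

*Proof.* Let $B$ be the normalization of $R/\mathfrak p$. It is a local ring, finite over $R$, with residue field $\mathbb C$. Write $\mathfrak n$ for its maximal ideal and $\kappa$ for its fraction field. By Seidenberg's theorems, $L$ preserves $B$ and $\mathfrak n=\sqrt{\mathfrak mB}$.

Take a convergent basis $\xi_j$, with dual basis $\sigma_j$. Let $\rho_j$ be the residue of $\sigma_j$ along $D_i$. By (ii), $\rho_j\in B$.

Choose $t\in\mathcal O_{X,x}$ with $v_i(t)=1$. At a general point of $D_i$, take residues in the identities $df=\sum\xi_j(f)\sigma_j$ and $dt/t=\sum(\xi_j(t)/t)\sigma_j$. This gives
$$\sum_j\rho_j\,\xi_j(f)=0,\qquad\sum_j\rho_j\,\frac{\xi_j(t)}t=1\qquad\text{in }\kappa.\tag{1}$$
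The first identity holds for convergent $f$, hence for $f\in R$ by continuity. Thus $\sum\rho_j\xi_j$ is the zero derivation of $\kappa$.

Each $\xi_j$ acts on the line $V_a=\mathfrak p^aR_{\mathfrak p}/\mathfrak p^{a+1}R_{\mathfrak p}=\kappa\,t^a$. By (1) and the Leibniz rule, $\sum\rho_j\xi_j$ acts on $V_a$ as multiplication by $a$.

Let $c_j\in\mathbb C$ be the class of $\rho_j$ modulo $\mathfrak n$, and put $\delta=\sum c_j\xi_j\in L$. On $V_a$ we have
$$\delta-a=\sum_j(c_j-\rho_j)\,\xi_j,\qquad c_j-\rho_j\in\mathfrak n.\tag{2}$$

Put $M=\mathfrak p^{(a)}/\mathfrak p^{(a+1)}\subset V_a$ and $N=BM$. The $\xi_j$ preserve every $\mathfrak n^eN$. Hence (2) gives
$$(\delta-a)^eM\subset M\cap\mathfrak n^eN.$$
The module $N$ is finite over $R$, and its $\mathfrak n$-adic and $\mathfrak m$-adic topologies agree. By Artin–Rees, for each $l$ we have $M\cap\mathfrak n^eN\subset\mathfrak m^lM$ when $e$ is large. So $(*)$ applies to $\delta$. ∎

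**Proposition 2.3.** *There is a grading $R=\prod_{w\in\mathbb N^k}R_w$ such that $v_i(f)=w_i$ for every nonzero $f\in R_w$. The module $L$ has a basis of derivations of degree zero.*

*Proof.* We construct commuting semisimple Euler fields $\theta_i$ for the $\mathfrak p_i$ by induction. Suppose that $\theta_1,\dots,\theta_j$ are given.

Their joint eigenspaces grade each $R/\mathfrak m^l$, and the transition maps are surjective on each eigenspace. In the limit, $R$ is the product of the joint eigenspaces. By the definition of an Euler field, a nonzero eigenvector $f$ of $\theta_i$ has eigenvalue $v_i(f)$. We thus have an $\mathbb N^j$-grading.

Stable ideals contain the homogeneous components of their elements. Consequently, each $\eta\in L$ is a convergent sum of homogeneous derivations $\eta_u\in L$, with $u\in\mathbb Z^j$.

Let $\eta$ be an Euler field for $\mathfrak p_{j+1}$. The ideals $\mathfrak p_{j+1}^{(a)}$ are homogeneous, so the component $\eta_0$ is again an Euler field. It commutes with $\theta_1,\dots,\theta_j$. By $(*)$, we can take $\theta_{j+1}=(\eta_0)_s$. This completes the construction of the grading.

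Submodules of $L$ are closed, so $L$ is generated by homogeneous elements. By Nakayama's lemma it has a homogeneous basis. Let $\xi$ be a basis element of degree $u$, and suppose that $u_i\ne0$. Since $\xi$ does not decrease $v_i$, we have $u_i>0$. Hence $\xi(\mathfrak p_i^{(a)})\subset\mathfrak p_i^{(a+1)}$ for all $a$.

By approximation in the Krull domain $R$, there is $g\in\operatorname{Frac}R$ with $v_i(g)=-1$ and with no other poles. Then $g\xi$ preserves $R$ and all the $\mathfrak p_j$, so $g\xi\in L$. Since $\xi$ belongs to a basis, this forces $g\in R$, a contradiction. ∎

## 3. Proofs of Theorem A, Corollary B and Theorem D

### 3.1. The graded ring

From now on, choose the $\xi_j$ of degree zero and the $z_l$ homogeneous. Put
$$S=R_0,\qquad A=\bigoplus_wR_w,\qquad\Gamma=\{w:R_w\ne0\}.$$

The ring $S$ is a quotient of a power series ring in the $z_l$ of degree zero. The other $z_l$ have degrees in $\mathbb N^k\setminus\{0\}$. It follows that each $R_w$ is a finite $S$-module and that $A=S[z_l]$. Every homogeneous ideal $\mathfrak a\subset A$ satisfies $\mathfrak aR\cap A=\mathfrak a$, and $R$ is the completion of $A$ at $(z_l)$.

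The ring $A$ is normal. Indeed, its normalization is graded, and a homogeneous fraction integral over $A$ lies in $R$, hence in some $R_w$. Therefore $S$ is normal too.

We also write $\mathfrak p_i$ and $\mathfrak d$ for the corresponding homogeneous ideals of $A$. Thus $\mathfrak p_i=\bigoplus_{w_i>0}R_w$. Minimal primes of homogeneous ideals are contained in $(z_l)$, and completion preserves their heights. Lemma 2.1 therefore gives:

> $(**)$ A height one prime of $A$ that contains $\mathfrak d$, or contains a nonzero homogeneous ideal preserved by all $\xi_j$, is one of the $\mathfrak p_i$.

**Lemma 3.1.** *Let $F$ be an algebraically closed field of characteristic zero. Let $A'$ be a finitely generated normal $\mathbb N^k$-graded $F$-domain of dimension $d$, with $A'_0=F$. Put $V=\operatorname{Spec}A'$. Suppose that the primes $\mathfrak p'_i=\bigoplus_{w_i>0}A'_w$ have height one, and let $\Delta\subset V$ be the union of their zero sets.*

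*Suppose that the $F$-derivations of degree zero form a space of dimension $d$, and that a basis of this space is pointwise linearly independent outside the union of $\Delta$ and a closed set of codimension at least two. Then $V$ is toric under the grading torus, with boundary $\Delta$.*

*Proof.* The graded automorphisms of $A'$ form a linear algebraic group $G$. Its Lie algebra is the space of derivations of degree zero. Hence $\dim G=d$, and $G$ has an open orbit $U$ with finite stabilizers. This orbit contains every point where the basis is independent.

As a quotient of $G$ by a finite group, $U$ is affine. So $V\setminus U$ has pure codimension one, and is therefore contained in $\Delta$. Since $G$ preserves $\Delta$, we get $U=V\setminus\Delta$.

Let $\mathbb T\subset G$ be the image of the grading torus. Its stabilizers on $U$ are finite, so all its orbits in $U$ are closed. As $U$ is affine, they are separated by $\mathbb T$-invariant regular functions.

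Let $\varphi$ be such a function. If it had a pole along $\mathfrak p'_i$, we could write $1/\varphi=f/g$ with nonzero homogeneous elements $f\in\mathfrak p'_i$ and $g\notin\mathfrak p'_i$ of equal degree. This contradicts the definition of $\mathfrak p'_i$. By normality, $\varphi\in A'_0=F$. Thus $U$ is a single $\mathbb T$-orbit. ∎

Put $K=\operatorname{Frac}S$ and $s=\dim S$.

**Proposition 3.2.** *The restrictions $\xi_j|_S$ span a $K$-space of dimension $s$. The variety $\operatorname{Spec}(A\otimes_S\overline K)$ is toric of dimension $n-s$, and the $\mathfrak p_i$ define its boundary divisors.*

*Proof.* By the dimension formula, $\operatorname{Frac}A$ has transcendence degree $n-s$ over $K$. Let $r\le s$ be the dimension of the span of the $\xi_j|_S$. The space
$$\mathfrak g=\Big\{\eta\in\bigoplus_jK\xi_j:\ \eta|_S=0\Big\}$$
has dimension $n-r$. A basis of it consists of $K$-derivations that are linearly independent over $\operatorname{Frac}A$. Hence $n-r\le n-s$, and so $r=s$.

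Every degree zero $K$-derivation of $A\otimes_SK$ lies in $\mathfrak g$. Indeed, after multiplication by a nonzero element of $S$ it preserves $A$. It then extends to a degree zero element of $L$, which lies in $\bigoplus S\xi_j$.

The ring $A'=A\otimes_S\overline K$ is normal and $\mathbb N^k$-graded with $A'_0=\overline K$, so it is a domain. Its degree zero derivations form the space $\mathfrak g\otimes_K\overline K$. A basis of this space is pointwise independent wherever $\mathfrak d$ does not vanish. Since $\mathfrak p_i\cap S=0$, the ideals $\mathfrak p_iA'$ have height one. By $(**)$, Lemma 3.1 applies. ∎

In particular, $\Gamma$ is a normal affine monoid of rank $n-s$, its facets correspond to the $\mathfrak p_i$, and $R_w$ has rank one over $S$ for every $w\in\Gamma$.

### 3.2. Proof of Theorem A

A toric pair has smooth interior. Its logarithmic forms have a basis of forms $d\chi/\chi$, with $\chi$ a character, and these have constant residues. So (i)–(iii) are necessary.

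Conversely, assume (i)–(iii). If $k=0$, then $X$ is smooth at $x$ and there is nothing to prove. Let $k>0$. We first show that $S=\mathbb C$.

Suppose that the maximal ideal $\mathfrak m_S$ of $S$ is nonzero. The $\xi_j$ have degree zero, so $\mathfrak m_SR$ is stable. By Lemma 2.1,
$$I\subset\sqrt{\mathfrak m_SR}.\tag{3}$$
Since $I\ne0$, there is $w\in\Gamma$ with all $w_i>0$. By Gordan's lemma, $A^{(w)}=\bigoplus_{e\ge0}R_{ew}$ is a finitely generated $S$-algebra. Its homogeneous elements of positive degree lie in $I$. By (3), they are nilpotent modulo $\mathfrak m_SA^{(w)}$.

Hence $R_{ew}=\mathfrak m_SR_{ew}$ for large $e$, and Nakayama's lemma gives $R_{ew}=0$. This is impossible, because $R_w\ne0$ and $R$ is a domain. So $S=\mathbb C$.

By Proposition 3.2, $V=\operatorname{Spec}A$ is a toric variety whose boundary $\Delta$ is defined by the $\mathfrak p_i$. At its vertex $o$, the isomorphism $\widehat{\mathcal O}_{V,o}\cong R$ identifies the ideals of $\Delta$ and $D$.

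Artin's theorem [Ar] says that a formal solution of convergent analytic equations can be approximated to any order by convergent solutions. It gives a homomorphism of analytic local rings $\psi:\mathcal O_{V,o}\to\mathcal O_{X,x}$ that agrees with this isomorphism modulo $\mathfrak m^2$ and maps the ideal of $\Delta$ into that of $D$.

The map $\psi$ is surjective on cotangent spaces, hence surjective. Both rings are domains of dimension $n$, so $\psi$ is an isomorphism. It identifies $D$ with a union of branches of $\Delta$. Both divisors have $k$ branches, so it identifies $D$ with $\Delta$. ∎

### 3.3. Proof of Corollary B

By Theorem A, the non-toroidal locus is
$$\overline{\operatorname{Sing}(X\setminus D)}\ \cup\ \Pi,$$
where $\Pi$ is the set of points at which the residues are unbounded.

Apply Flenner's theorem [Fl] near a general point of each component of $\operatorname{Sing}(X\setminus D)$. It shows that every component has codimension two.

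The residues of a local basis are rational functions on the normalization of $D$. Their polar sets have pure codimension one there, and $\Pi$ is locally the image of these sets under a finite map. So $\Pi$ is empty or of pure codimension two in $X$.

Toroidal pairs are log canonical. Conversely, suppose that $(X,D)$ is log canonical near $x$. Then (iii) holds by [Dr, GK]. Logarithmic 1-forms extend to logarithmic forms on a log resolution [GKKP, Theorem 1.5]. Their residues are therefore holomorphic on the strict transform of $D$, which gives (ii). By Theorem A, the pair is toroidal at $x$. ∎

### 3.4. Proof of Theorem D

Proposition 3.2 gives the assertions on $\Gamma$, the ranks and the branches. If $s=0$, nothing remains to be proved, so let $s>0$.

Call an ideal of $S$ stable if the $\xi_j$ preserve it. Let $\mathfrak e$ be the intersection of all nonzero stable primes of $S$. As in Lemma 2.1, it contains the $s\times s$ minors of $(\xi_jz_l)_{\deg z_l=0}$. These are not all zero, by Proposition 3.2. Thus $\mathfrak e$ is a nonzero stable ideal. On $W=\operatorname{Spec}S\setminus V(\mathfrak e)$, every nonzero stable ideal becomes the unit ideal.

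For $w\in\Gamma$, put $R_w^*=\{f\in\operatorname{Frac}A:fR_w\subset S\}$. This module is nonzero and is preserved by the $\xi_j$. Hence
$$R_wR_w^*\qquad\text{and}\qquad R_wR_{w'}R_{w+w'}^*$$
are nonzero stable ideals of $S$. It follows that, on $W$, the $R_w$ are invertible and the multiplication maps are isomorphisms.

The ideal $\mathfrak eA$ lies in no $\mathfrak p_i$. By $(**)$, it has height at least two. Since $A$ is normal, $R_w=H^0(W,R_w)$ for every $w$. For $w=0$, this forces $\operatorname{ht}\mathfrak e\ge2$. The same equality then shows that every $R_w$ is reflexive.

It remains to prove that $\operatorname{Der}_{\mathbb C}(S)$ is free. The $\theta_i$ span a complex vector space $\mathfrak t$ of dimension $\operatorname{rank}\Gamma=n-s$. Its elements are semisimple, whereas elements of $\mathfrak mL$ are nilpotent on every $R/\mathfrak m^l$. So $\mathfrak t\cap\mathfrak mL=0$, and a basis of $\mathfrak t$ extends to an $S$-basis of $\bigoplus S\xi_j$.

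Since $\mathfrak t$ kills $S$, the image $E$ of $\bigoplus S\xi_j$ in $\operatorname{Der}_{\mathbb C}(S)$ has $s$ generators. It has rank $s$, so it is free. The annihilator of $\operatorname{Der}_{\mathbb C}(S)/E$ is nonzero. It is stable, because $E$ is closed under brackets and
$$\xi(a)\eta=[\xi,a\eta]-a[\xi,\eta].$$
Thus $E=\operatorname{Der}_{\mathbb C}(S)$ on $W$. As $E$ is free, $\operatorname{Der}_{\mathbb C}(S)$ is torsion-free and $\operatorname{ht}\mathfrak e\ge2$, equality holds everywhere. ∎

## 4. Hypersurfaces: proof of Theorem C

Let $\widetilde{\mathcal O}$ be the normalization of $\mathcal O$, and let $\mathfrak c$ be the conductor. In this section $\mathfrak p$ denotes a prime of $P$ containing $h$, and its height is taken in $P$.

Since $\Bbbk$ is perfect, the Jacobian criterion shows that $\Sigma$ is supported exactly on the non-regular locus of $\mathcal O$. This locus has codimension at least two in $\operatorname{Spec}P$.

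**Lemma 4.1.** *If $\operatorname{ht}\mathfrak p\le3$, then $J_{\mathfrak p}\subset\mathfrak c_{\mathfrak p}$. If equality holds, then $(\Omega_{\widetilde{\mathcal O}/P})_{\mathfrak p}=0$.*

*Proof.* Put $Q=P_{\mathfrak p}$, $B=\widetilde{\mathcal O}_{\mathfrak p}$ and $C=\mathfrak c_{\mathfrak p}$. The ring $B$ is normal, and its maximal ideals have height $\dim Q-1\le2$. So it is Cohen–Macaulay. The Auslander–Buchsbaum formula gives a resolution
$$0\longrightarrow Q^m\xrightarrow{\ \Lambda\ }Q^m\xrightarrow{\ e\ }B\longrightarrow0.$$
Comparing lengths at height one primes shows that $\det\Lambda$ is a unit times $h$. Rescale a column so that $\det\Lambda=h$. Let $\Lambda^\sharp$ be the adjugate matrix.

There are $B$-linear isomorphisms
$$C\cong\operatorname{Hom}_Q(B,Q/h)\cong\operatorname{Ext}^1_Q(B,Q).$$
The first sends $c$ to multiplication by $c$. The second is the connecting map of $0\to Q\xrightarrow{h}Q\to Q/h\to0$.

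The last module consists of row vectors modulo those of the form $\psi\Lambda$. The row vector $\varphi$ corresponds to the homomorphism $e(v)\mapsto\varphi\Lambda^\sharp v\bmod h$. Writing $\mathsf M$ for the module of $m\times m$ matrices over $Q$, we obtain
$$N:=C\otimes_QB\cong\mathsf M/(\Lambda\mathsf M+\mathsf M\Lambda).$$
Under this identification, the multiplication map $\mu:N\to C$ is
$$\mu(\Psi)=\operatorname{tr}(\Lambda^\sharp\Psi)\bmod h.$$

Let $\tau_l\in N$ be the class of the matrix $\partial_l\Lambda$, where $\partial_l=\partial/\partial x_l$. The formula for the derivative of a determinant gives $\mu(\tau_l)=\partial_lh$. Hence $J_{\mathfrak p}\subset C$.

Let $\mathfrak i$ be the kernel of $B\otimes_QB\to B$. We claim that
$$\mathfrak i\,\tau_l=0.\tag{4}$$
For $b\in B$, lift multiplication by $b$ to the resolution. This gives matrices with $U_0\Lambda=\Lambda U_1$. On $N$, the element $1\otimes b$ acts by $\Psi\mapsto U_0\Psi$, and $b\otimes1$ acts by $\Psi\mapsto\Psi U_1$. Differentiating the matrix identity gives
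$$U_0(\partial_l\Lambda)-(\partial_l\Lambda)U_1=\Lambda(\partial_lU_1)-(\partial_lU_0)\Lambda.$$
The right side is zero in $N$. The elements $1\otimes b-b\otimes1$ generate $\mathfrak i$, so (4) follows.

The sequence $0\to\mathfrak i\to B\otimes_QB\to B\to0$ splits over the first factor $B$. Tensoring it with $C$ gives
$$\ker\mu=\mathfrak iN\cong C\otimes_B\mathfrak i.$$
Now suppose that $J_{\mathfrak p}=C$. Then $N=\sum_lQ\tau_l+\mathfrak iN$. By (4), $\mathfrak iN=\mathfrak i^2N$. Therefore
$$C\otimes_B\Omega_{B/Q}=C\otimes_B(\mathfrak i/\mathfrak i^2)\cong\mathfrak iN/\mathfrak i^2N=0.$$
The finite $B$-module $C$ contains a nonzerodivisor, so it has full support. Hence $\Omega_{B/Q}=0$. ∎

Since $\mathcal O$ satisfies Serre's condition $S_2$, the inclusion $J\widetilde{\mathcal O}\subset\mathcal O$ can be checked in codimension one on $\operatorname{Spec}\mathcal O$. So Lemma 4.1 also gives the classical inclusion $J\subset\mathfrak c$.

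We need two further results.

* **Chevalley** [EGA, 7.5.7]. The completed tensor product over $\Bbbk$ of two complete Noetherian local domains with coefficient field $\Bbbk$ is a domain.
* **Grothendieck** [SGA2, XIII.2.1]. Let $T$ be a complete Noetherian local domain of dimension $d$, and let $f_1,\dots,f_q$ be nonunits. If $\operatorname{Spec}T/(f_1,\dots,f_q)$ is a union of two proper closed subsets, their intersection has dimension at least $d-q-1$.

**Lemma 4.2.** *If $(\Omega_{\widetilde{\mathcal O}/P})_{\mathfrak p}=0$ whenever $\operatorname{ht}\mathfrak p\le3$, then every irreducible component of $\operatorname{Spec}\mathcal O$ is normal.*

*Proof.* Let $h_1$ be an irreducible factor of $h$, and let $B$ be the normalization of $P/(h_1)$. It is a direct factor of $\widetilde{\mathcal O}$ and a complete local domain with residue field $\Bbbk$.

The ring $E=B\otimes_PB$ is the quotient of the $(2n-2)$-dimensional domain $B\,\widehat\otimes_{\Bbbk}B$ by the $n$ elements $x_l\otimes1-1\otimes x_l$. Let $\mathfrak i$ be the kernel of $E\to B$. The diagonal $Z=V(\mathfrak i)$ is an irreducible component of $\operatorname{Spec}E$, because both have dimension $n-1$.

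Suppose that there are other components, and let $Z'$ be their union. By Grothendieck's theorem, $\dim(Z\cap Z')\ge n-3$. The intersection is nonempty because $E$ is local. So some prime $\mathfrak q\in Z\cap Z'$ lies over a prime of $P$ of height at most three. By hypothesis $(\mathfrak i/\mathfrak i^2)_{\mathfrak q}=0$, and Nakayama's lemma gives $\mathfrak i_{\mathfrak q}=0$. Thus $\operatorname{Spec}E=Z$ near $\mathfrak q$, contradicting $\mathfrak q\in Z'$.

Hence $\mathfrak i$ is nilpotent. Let $\mathfrak p\ni h_1$ have height at most two. Then $\mathfrak i_{\mathfrak p}=\mathfrak i_{\mathfrak p}^2$, so $\mathfrak i_{\mathfrak p}=0$. The dimension $q$ of $B\otimes_P\kappa(\mathfrak p)$ over $\kappa(\mathfrak p)$ therefore satisfies $q^2=q$, so $q=1$. By Nakayama's lemma, $B_{\mathfrak p}=(P/(h_1))_{\mathfrak p}$.

The hypersurface $P/(h_1)$ is thus regular in codimension one. By Serre's criterion it is normal. ∎

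**Proof of Theorem C.**

*(a)⇒(b).* A basis is $x_1\partial_1,\dots,x_r\partial_r,\partial_{r+1},\dots,\partial_n$. The scheme $\Sigma$ is defined by squarefree monomials, so it is reduced.

*(b)⇒(c).* There is an exact sequence
$$0\to\operatorname{Der}(-\log h)\to P^{n+1}\xrightarrow{(\partial_1h,\dots,\partial_nh,\,h)}P\to\mathcal O/J\to0.$$
Thus $\mathcal O/J$ has projective dimension at most two, and its associated primes have height at most two. They therefore have height exactly two. As $\Sigma$ is reduced at these primes, it is reduced.

*(c)⇒(d).* An associated prime $\mathfrak p$ of $\mathfrak c/J\subset\mathcal O/J$ would be a generic point of $\Sigma$, of height two. The one-dimensional ring $\mathcal O_{\mathfrak p}$ is singular, hence not normal. So
$$\mathfrak c_{\mathfrak p}\subset\mathfrak p\mathcal O_{\mathfrak p}=J_{\mathfrak p},$$
a contradiction. Therefore $\mathfrak c=J$.

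*(d)⇒(a).* Write $h=h_1\cdots h_r$ with $h_i$ irreducible, and put $g_i=h/h_i$. By Lemmas 4.1 and 4.2, $\widetilde{\mathcal O}=\prod_iP/(h_i)$. Hence $g_i\in\mathfrak c=J$.

Choose derivations $\eta_i$ of $P$ with $\eta_i(h)\equiv g_i\pmod h$. Reducing modulo $h_j$ gives $g_j\eta_i(h_j)\equiv\delta_{ij}g_j$. Since $g_j$ is nonzero in the domain $P/(h_j)$, we get
$$\eta_i(h_j)\equiv\delta_{ij}\pmod{h_j}.$$
So the differentials of $h_1,\dots,h_r$ at the origin are linearly independent. The $h_i$ are therefore part of a coordinate system.

*The last assertion.* Suppose that $\Sigma$ is reduced, and let $\operatorname{ht}\mathfrak p\le3$. By Lemma 4.2, it suffices to show that $(\Omega_{\widetilde{\mathcal O}/P})_{\mathfrak p}=0$. This is clear if $\mathcal O_{\mathfrak p}$ is normal.

Otherwise, by Serre's criterion, a component of $\Sigma$ of codimension two passes through $\mathfrak p$. Thus $\mathfrak p$ is not the generic point of a component of codimension three. Since $\Sigma$ is reduced, all its associated primes contained in $\mathfrak p$ have height two. The argument for (c)⇒(d) gives $J_{\mathfrak p}=\mathfrak c_{\mathfrak p}$, and Lemma 4.1 applies. ∎
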